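\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\trel}{T_{\rm rel}}
\newcommand{\var}{\operatorname{Var}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\corr}{\operatorname{Corr}}
\newcommand{\eps}{\varepsilon}

\title{Sharp Super-Arrhenius Laws without Kinetic Constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Plaquette models were proposed as a way of obtaining the slow relaxation of glasses from a short range Hamiltonian instead of from kinetic constraints. In this paper we ask which relaxation laws such a Hamiltonian can have. Our main result is that, for every nondecreasing function $E$ computable in linear space, there is a translation invariant nearest neighbour spin model on $\Z^2$, with no phase transition, whose Glauber dynamics relaxes in time roughly $e^{\beta E(\beta)}$. This covers the range from Arrhenius to doubly exponential growth. In particular, we obtain a Hamiltonian with the relaxation time $\exp((1+o(1))\beta^2/(2\ln2))$ of the East model. As a consequence, it is undecidable whether a spin model is a strong or a fragile glass.
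\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the growth of the relaxation time $\trel$ of a lattice spin system as the inverse temperature $\beta$ tends to infinity. A glass former is called \emph{strong} if $\ln\trel$ grows linearly in $\beta$ (Arrhenius scaling), and \emph{fragile} if it grows faster. Data for fragile liquids are often fitted by the parabolic law $\ln\trel\approx c\beta^2$ \cite{ECG}, or by other powers of $\beta$ \cite{AM}.

Kinetically constrained models (KCMs) reproduce this behaviour rigorously. The East model satisfies $\ln\trel\sim\beta^2/(2\ln2)$ \cite{AD,CMRT}, and the main two dimensional universality classes have $\ln\trel$ of order $\beta$, $\beta^2$ or $e^{\Theta(\beta)}$ (see \cite{HT}). However, the constraints in these models are put in by hand. Plaquette models \cite{NM,GN} were studied in order to show that the same laws can arise from an ordinary Hamiltonian, with no disorder and no phase transition, under ordinary single spin dynamics.

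Rigorous results in this direction are few. Chleboun and Smith \cite{CS} proved Arrhenius scaling for the square plaquette model on a critical length scale. For the triangular plaquette model, which was the intended example of the parabolic law, Bartholdi, Hartarsky and Mitrofanov \cite{BHM} recently proved that in infinite volume
\[
e^{\beta^2/C}/C\le\trel\le Ce^{e^{C\beta}}.
\]
They also found sharp asymptotics on dyadic tori of side $e^{o(\beta)}$. Their work is the closest to ours. It shows that super-Arrhenius relaxation is possible, but it does not identify the law. We know of no finite range Hamiltonian whose infinite volume relaxation time has been shown to be $e^{\Theta(\beta^2)}$.

Our main result (Theorem \ref{main}) provides such a Hamiltonian, and shows that essentially every law between Arrhenius and doubly exponential also occurs. The models have finitely many spin values and finite nearest neighbour interactions which do not depend on $\beta$. At every temperature they have a unique Gibbs measure and an analytic free energy. The slow relaxation is seen at a typical site: the spin autocorrelation stays close to $1$ until roughly the time $\trel$. For laws such as $c\beta^\alpha$ we obtain the leading constant in $\ln\trel$ (Corollary \ref{laws}). Our second result (Theorem \ref{undec}) is that no algorithm can tell strong models from fragile ones.

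The construction uses the classical simulation of machines by tilings \cite{Berger}, with bonds of different strengths as in tile assembly \cite{Winfree}. Tilings have been used to prescribe the \emph{static} behaviour of Gibbs measures as $\beta\to\infty$ \cite{CH,GST}, and undecidability is known for quantum spectral gaps and quantum mixing \cite{CPW,Open}. Computation has also been proposed as a source of slow dynamics, numerically in \cite{ZKCMR} and for constrained dynamics in \cite{BGKL}.

The main difficulty is the upper bound. At positive temperature every faulty or incomplete computation occurs somewhere, and the spectral gap detects the deepest trap however rare it is. We arrange that every configuration can be taken apart by small pieces, each of which releases enough free energy to pay for its own description. This is modelled on the rectangle removal paths of \cite{CS}. We combine it with the polymer dynamics of \cite{FFG,CGGPSV} to obtain bounds which are uniform in the volume.

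\subsection{Guide to Paper}

Section \ref{sec:not} fixes notation and describes the mechanism informally, and Section \ref{sec:res} states the results. The Hamiltonian is constructed in Section \ref{sec:model}. Section \ref{sec:paths} gives a general canonical path bound for lattice gases and applies it to our model. Sections \ref{sec:proof} and \ref{sec:undec} contain the proofs of the two theorems.

\section{Notation and Background}\label{sec:not}

\subsection{Basic Conventions}

We write $\N=\{1,2,\dots\}$ and $[i:j]=\{i,\dots,j\}$, and $e_1,e_2$ for the basis vectors of $\Z^2$. Distances and diameters are in the $\ell^\infty$ norm, while adjacency refers to nearest neighbours. The letter $C$ denotes a constant which may change from line to line but does not depend on $\beta$. Unless we say otherwise, inequalities involving $\beta$ are asserted for $\beta$ sufficiently large.

A \emph{counter machine} has finitely many states and finitely many nonnegative integer counters. In one step it may test the counters for zero and change each by at most one.

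\begin{defn}[Admissible laws]
A nondecreasing function $E:\N\to\N$ is \emph{admissible} if some counter machine computes $E(n)$ from $n$ in $2^{O(n)}$ steps. For real $y\ge1$ we set $E(y)=E(\lfloor y\rfloor)$.
\end{defn}

By the usual simulation of a tape by counters \cite{FMR}, it is enough that a Turing machine computes $E(n)$ in space $O(n)$. Thus there are admissible functions asymptotic to $n/(2\ln2)$, to $\ln n$, to $2^n$, and to $cn^\alpha$ for rational $c,\alpha>0$.

\subsection{Equilibrium Gibbs Measures}

A \emph{nearest neighbour model} consists of a finite set $\Sigma$ and a formal Hamiltonian
\[
\mathcal H(\xi)=\sum_{x\in\Z^2}\big[\Phi_0(\xi_x)+\Phi_1(\xi_x,\xi_{x+e_1})+\Phi_2(\xi_x,\xi_{x+e_2})\big],\qquad \xi\in\Sigma^{\Z^2},
\]
where the $\Phi_i$ are real valued and do not depend on $\beta$. We write $\pi$ for a Gibbs measure and $\psi(\beta)=\lim|\Lambda|^{-1}\ln Z_\Lambda$ for the pressure.

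We also use \emph{lattice gases}. Here each site is vacant or holds a \emph{tile} from a finite set, and we identify a configuration $\sigma$ with its set of placed tiles. A finite configuration has weight $W(\sigma)=z^{|\sigma|}e^{-\beta H(\sigma)}$, where $z>0$ and $H$ is a translation invariant nearest neighbour energy which vanishes on pairs of vacancies. We write $\mu_\Lambda\propto W$ for the measure on a finite set $\Lambda$ with vacant boundary condition. For a finite $Q\subset\sigma$ put
\[
\rho(Q,\sigma)=z^{|Q|}e^{-\beta(H(\sigma)-H(\sigma\setminus Q))},
\]
which makes sense also for infinite $\sigma$. Let $F$ be an event on which $Q\subset\sigma$ and $\rho(Q,\sigma)\le y$. Then any Gibbs measure $\mu$ of the gas satisfies
\begin{equation}\label{dlr}
\mu(F)\le y\,\mu(\{\sigma\setminus Q:\sigma\in F\})\le y .
\end{equation}

\subsection{Glauber Dynamics and Relaxation Time}

In the heat bath Glauber dynamics $\xi(t)$, each spin is resampled at rate one from its conditional distribution given the others. The Dirichlet form is $\mathcal D(f)=\sum_x\pi(\var_xf)$.

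\begin{defn}[Relaxation time]
The relaxation time $\trel$ is the smallest constant such that $\var_\pi f\le\trel\,\mathcal D(f)$ for all local functions $f$.
\end{defn}

Let $|\nabla_xf|$ be the oscillation of $f$ when the state of $x$ varies and the other sites are fixed. For a measure $\nu$ put $\mathcal E_\nu(f)=\sum_x\nu(|\nabla_xf|^2)$. Every spin value has conditional probability at least $e^{-C\beta}$, so
\begin{equation}\label{compare}
\mathcal E_\pi(f)\le e^{C\beta}\mathcal D(f).
\end{equation}

\subsection{Heuristics}

Our model is built on a dilute gas of rigid objects called \emph{rafts}. A raft of level $n$ is a $B_n\times B_n$ array of \emph{bricks}, each made of about $e^{An}$ tiles. Neighbouring bricks are joined by one bond of energy $J$. Each brick contains a computation which checks that $JB_n\approx E(n)$ and ensures that it fits only one place in the array. To build or destroy a raft one must pass through a half built raft, at an energy cost of about $JB_n$.

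Vacancies have excited states of energy $A$, so each tile has an entropic cost of order $e^{-A\beta}$. This lets the system measure its temperature. The rafts which cover the most space have level $n\approx\beta$, and they live for a time $e^{\beta E(\beta)}$. Rafts of much higher level are not traps, because removing a single brick gains more entropy than its four bonds are worth. A layer of Ising spins copies the sign of the nearest raft, and so makes the slow relaxation visible at every site.

Faulty structures are controlled by a hierarchy of bond strengths. Bonds within a row of a brick are stronger than bonds between rows, which are stronger than bonds between bricks. An incomplete object then has a broken bond that outweighs all its attachments, and removing it lowers the energy.

\section{Main Results}\label{sec:res}

\begin{thm}[Prescribed Relaxation Laws]\label{main}
Let $E$ be admissible and $0<\eps<1/2$. There are a nearest neighbour model on $\Z^2$, a function $s:\Sigma\to\{-1,1\}$ and a constant $C$ for which the following hold, where
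\[
T_-=\exp\big((1-\eps)\beta E((1-\eps)\beta)-C\beta\big),\qquad T_+=\exp\big(\beta E((1+\eps)\beta)+C\beta\big).
\]
\begin{enumerate}
\item For every $\beta>0$ the Gibbs measure $\pi$ is unique, and $\pi(s(\xi_0))=0$. The pressure is real analytic on $(0,\infty)$.
\item For all sufficiently large $\beta$, we have $T_-\le\trel\le T_+$.
\item The stationary autocorrelation $\corr(t)=\mathbb E_\pi[s(\xi_0(0))\,s(\xi_0(t))]$ tends to $1$ as $\beta\to\infty$, uniformly in $t\le T_-$. For large $\beta$ it satisfies $0\le\corr(t)\le e^{-t/T_+}$ for all $t$.
\end{enumerate}
If $\ln E(n)=o(n)$, then a single model has these properties for every $\eps$.
\end{thm}

The examples of admissible functions above give the following.

\begin{cor}[Parabolic and Other Laws]\label{laws}
There is a nearest neighbour model on $\Z^2$, with a unique Gibbs measure and analytic pressure at all temperatures, for which
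\[
\trel=\exp\Big((1+o(1))\frac{\beta^2}{2\ln2}\Big).
\]
There are also such models with $\ln\trel\sim c\beta^\alpha$ for any rational $c>0$ and $\alpha>1$, with $\ln\trel\sim\beta\ln\beta$, and with $\ln\trel=e^{\Theta(\beta)}$.
\end{cor}

\begin{thm}[Undecidability of Fragility]\label{undec}
No algorithm can decide, given a nearest neighbour model with interaction values in $\Z+\Z\ln2$, whether $\trel\le e^{O(\beta)}$. This remains true for models promised to have a unique Gibbs measure and analytic pressure at all temperatures, and to satisfy either $\trel\le e^{O(\beta)}$ or $\ln\trel\sim\beta^2$.
\end{thm}

\begin{remark}\label{thermo}
Our models have pressure $\psi(\beta)=\ln(1+Me^{-A\beta})+O(e^{-10A\beta})$, which to leading order is that of independent two level systems. The constants $A$ and $M$ can be taken to be the same for any finite list of laws $E$. The leading low temperature thermodynamics therefore says nothing about fragility.
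\end{remark}

\begin{remark}
Taking independent layers gives the same results on $\Z^d$ for all $d\ge2$. The Hamiltonians are built for the purpose and have many spin values. We make no claim about the triangular plaquette model itself, or about divergences at positive temperature.
\end{remark}

\section{Construction of the Model and Preliminary Calculations}\label{sec:model}

\subsection{The Machine}

For an integer $a\ge8$ set
\[
w_n=2^{an},\qquad A=2a\ln2,\qquad J=20a,\qquad B_n=1+\lceil E(n)/J\rceil .
\]
Then $w_n^2=e^{An}$, $J>14A$, $B_n\ge2$ and $E(n)\le JB_n\le E(n)+2J$. We fix $a$ so large that, for every $n$, both $E(n)+1$ and the time to compute $E(n)$ are at most $w_n^{1/4}$, and so that
\begin{equation}\label{star}
B_n\le E(n)+1\le w_n^{\eps/4}\quad\text{for all large }n .
\end{equation}
This is the only dependence of the model on $\eps$. If $\ln E(n)=o(n)$ then \eqref{star} holds automatically for every $\eps$, which accounts for the last sentence of Theorem \ref{main}.

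Let $\Gamma_n$ be the grid on $[1:B_n]^2$, together with one \emph{extra edge} from a new vertex $(0,1)$ to $(1,1)$. An edge $e$ with tail $(i,j)$ has \emph{type} $0$ if its head is $(i+1,j)$, and type $1$ if its head is $(i,j+1)$. Its \emph{label} is
\[
\lambda_n(e)=w_n/2+2(iB_n+j)+\operatorname{type}(e)\in(w_n/2,w_n].
\]
The label determines both $n$ and $e$.

A \emph{bounded machine} has finitely many states and $k$ counters with values in $[0:w]$. The \emph{width} $w\ge1$ is arbitrary but fixed during a run. The \emph{flag} of a counter is $\mathsf l$, $\mathsf r$ or $\mathsf m$ according as the counter equals $0$, $w$ or neither. A partial transition function maps a state $q$ and a vector of flags $\phi$ to a new state and increments $d\in\{-1,0,1\}^k$ which keep the counters in range. There is a start state, which no transition enters, and a final state, which no transition leaves. Each pair $(q,\phi)$ has a \emph{left colour} and a \emph{right colour} in $\{0,1,2\}$.

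A \emph{run} is any finite sequence of successive machine configurations. It is \emph{complete} if it begins in the start state, with arbitrary counter values, and ends in the final state.

\begin{lemma}[The Machine]\label{machine}
There are a bounded machine and integers $D_n$, with $w_n<D_n\le Cw_n$, such that:
\begin{enumerate}
\item In any run, the colour $1$ appears at most four times.
\item Complete runs are in bijection with pairs $(n,v)$, where $n\in\N$ and $v\in[1:B_n]^2$. The run $(n,v)$ has width $w_n$, and is indexed by an interval of times which contains $[0:D_n]$ and is contained in $[-D_n/3,4D_n/3]$.
\item In the run $(n,v)$, each edge $e$ of $\Gamma_n$ at $v$ is displayed as a word of consecutive colours: a $1$, then $\lambda_n(e)-1$ copies of $2$, then a $0$. The word is on the right if $v$ is the tail of $e$, and on the left if $v$ is the head. It begins at time $D_n$ if $v$ is the tail and $e$ has type $0$, or if $v$ is the head and $e$ has type $1$. Otherwise it begins at time $0$. All other colours are $0$.
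\end{enumerate}
\end{lemma}

\begin{proof}
The machine reads $n$ and $v=(i,j)$ from its first three counters, and checks that $n\ge1$ and that the other counters vanish. It checks that $w=2^{an}$ by repeated doubling, computes $B_n$, and checks that $1\le i,j\le B_n$. It then loads the labels of the edges at $v$ into four counters, using $0$ for a missing edge. It gets stuck if a check fails or a counter would overflow. On a valid input there is no overflow, by the choice of $a$, and this stage takes at most $Cw_n$ steps. All its colours are $0$.

Two display stages follow. In each, the two appropriate label counters are decreased by one per step until they vanish. The corresponding colour is $0$ when the counter vanishes. Otherwise it is $1$ in the first step of the stage and $2$ afterwards. The first stage begins at time $0$ and lasts while a further counter sweeps $b$ times between $0$ and $w$, so its duration $D_n$ depends only on $n$. The second stage ends in the final state once both words are finished. For a large constant $b$ this gives (2) and (3). The colour $1$ occurs in only two states, and neither can be visited twice, which gives (1).
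\end{proof}

\subsection{Tiles and the Hamiltonian}

A row of tiles will describe a machine configuration with counters $c_1,\dots,c_k$. The tile in column $y\in[0:w]$ records the signs of the numbers $y-c_j$.

Formally, a tile consists of a \emph{sign} in $\{-1,1\}$, a state $q$, flags $\phi$, a \emph{mark} $p\in\{\mathsf l,\mathsf m,\mathsf r\}$ and a vector $u\in\{-1,0,1\}^k$. If $p=\mathsf l$, we require that $u_j=0$ when $\phi_j=\mathsf l$ and $u_j=-1$ otherwise. If $p=\mathsf r$, we require that $u_j=0$ when $\phi_j=\mathsf r$ and $u_j=1$ otherwise.

Consider two adjacent tiles, and use primes for the right or upper one. They \emph{match} if they have the same sign and one of the following holds. Otherwise they \emph{clash}.
\begin{enumerate}
\item[(M1)] They are side by side, $p\ne\mathsf r$, $p'\ne\mathsf l$ and $(q,\phi)=(q',\phi')$. Moreover each $(u_j,u_j')$ has the form $(\sgn y,\sgn(y+1))$ with $y\in\Z$.
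\item[(M2)] They are side by side, $p=\mathsf r$, $p'=\mathsf l$, and the right colour of $(q,\phi)$ equals the left colour of $(q',\phi')$.
\item[(M3)] One is above the other, $p=p'$, and the transition function maps $(q,\phi)$ to $(q',d)$. Moreover each $(u_j,u_j')$ has the form $(\sgn y,\sgn(y-d_j))$ with $y\in\Z$.
\end{enumerate}

Let $K=(k+8)J$. Each side of a tile has a \emph{strength}, which is zero except in the following cases.
\begin{itemize}
\item The left side has strength $4K$ if $p\ne\mathsf l$. The right side has strength $4K$ if $p\ne\mathsf r$.
\item If $p=\mathsf l$, the top has strength $K$ unless $q$ is final, and the bottom has strength $K$ unless $q$ is the start state.
\item The left side has strength $J$ if $p=\mathsf l$ and the left colour is $1$. The right side has strength $J$ if $p=\mathsf r$ and the right colour is $1$. These sides are called \emph{ports}.
\end{itemize}
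The energy $H(\sigma)$ is $20K$ times the number of clashes, plus the total strength of the sides which face a vacancy.

Matched sides have equal strengths, and removing one tile of a clash lowers the energy of that pair by at least $16K$. Hence, for finite $Q\subset\sigma$,
\begin{equation}\label{removal}
H(\sigma)-H(\sigma\setminus Q)\ge\kappa_{\rm free}(Q)-\kappa_{\rm matched}(Q),
\end{equation}
where the two terms are the total strengths of the boundary sides of $Q$ which are respectively unmatched and matched in $\sigma$.

\begin{defn}[The Model]\label{model}
A spin is a pair $\xi_x=(\tau_x,s_x)$, where $s_x=s(\xi_x)\in\{-1,1\}$ and $\tau_x$ is either a tile or a number in $[0:M]$. In the latter case $x$ is vacant, and this defines a gas configuration $\sigma$. Let $\hat s_x$ be the sign of the tile at $x$ if there is one, and $\hat s_x=s_{x-e_1}$ otherwise. The Hamiltonian is
\[
\mathcal H(\xi)=H(\sigma)+A\,\#\{x:\tau_x\in[1:M]\}+K\,\#\{x:s_x\ne\hat s_x\}.
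\]
The integer $M\ge1$ is chosen in Proposition \ref{erodible}.
\end{defn}

For a box $\Lambda$, let $\pi_\Lambda$ be the finite volume measure with vacancies and $s=1$ outside $\Lambda$, in which the last two terms of $\mathcal H$ count only $x\in\Lambda$. Sum over the vacancy states, and over $s$ from right to left in each row. This shows that the law of $\sigma$ under $\pi_\Lambda$ is the lattice gas $\mu_\Lambda$ with activity
\[
z=(1+Me^{-A\beta})^{-1},
\]
and that the partition function is
\begin{equation}\label{Z}
Z_\Lambda=\big[(1+Me^{-A\beta})(1+e^{-K\beta})\big]^{|\Lambda|}\sum_{\sigma\text{ in }\Lambda}W(\sigma).
\end{equation}

\subsection{Rods, Bricks and Rafts}

A \emph{rod} is a nonempty horizontal sequence of tiles in which consecutive tiles match through (M1). It is \emph{complete} if its first mark is $\mathsf l$ and its last mark is $\mathsf r$. A \emph{stack} consists of complete rods in consecutive rows and in the same columns, with all vertical pairs matched.

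\begin{lemma}[Stacks Encode Runs]\label{stacks}
Up to translation and sign, complete rods correspond to machine configurations and stacks correspond to runs. If two complete rods in consecutive rows share a column and do not clash with each other, then they occupy the same columns.
\end{lemma}

\begin{proof}
Number the columns of a complete rod $0,\dots,w$. By (M1) and the conditions at the two ends, $u_j=\sgn(y-c_j)$ in column $y$ for a unique $c_j\in[0:w]$, and $\phi_j$ is the flag of $c_j$.

Now take two rods as in the statement. In their leftmost common column one of them has mark $\mathsf l$, so both do by (M3). The same holds on the right. Let $c_j$ and $c_j'$ be their counters. In column $c_j$, (M3) gives $\sgn(c_j-c_j')=\sgn(-d_j)$. If $d_j=0$ then $c_j'=c_j$. If $d_j=1$ then $c_j'>c_j$, and (M3) in column $c_j+1$ gives $c_j'\le c_j+1$. The case $d_j=-1$ is symmetric. So the upper rod is the successor of the lower one. Conversely, every run clearly gives a stack.
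\end{proof}

A \emph{brick} is the stack of a complete run. No tile outside a brick can match it through (M1) or (M3). Hence a rod or stack in $\sigma$ which meets a brick of $\sigma$ is contained in that brick. The only boundary sides of a brick with positive strength are its ports, and there is one for each edge at $v$.

\begin{defn}[Rafts]
For each $v=(i,j)\in[1:B_n]^2$, place the brick $(n,v)$ so that the left tile of its time $0$ row is at $\big((i+j)(w_n+1),(i-j)D_n\big)$. Give all these bricks the same sign. Any translate of the result is a \emph{raft of level $n$}. For a set $U$ of bricks of a raft, $\partial U$ denotes the set of edges of $\Gamma_n$ with exactly one endpoint in $U$. We identify these edges with the corresponding ports of $U$.
\end{defn}

\begin{lemma}[Properties of Rafts]\label{rafts}
Let $G$ be a raft of level $n$.
\begin{enumerate}
\item $G$ is connected and has no clash. The two ports of each grid edge face each other, and the port of the extra edge faces a site outside $G$. In particular $H(G)=J$.
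\item Suppose that a brick of $G$ is present in $\sigma$, and that its port for the edge $e$ faces a brick of $\sigma$ none of whose tiles is in a clash. Then $e$ is a grid edge, and the second brick is the brick of $G$ at the other end of $e$.
\item A set $U$ of bricks of $G$ is determined by $\partial U$. If $U\ne\emptyset$ then $|\partial U|\ge1$, with equality only for $U=G$. If $U$ has $\lfloor B_n^2/2\rfloor$ bricks then $|\partial U|\ge B_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Bricks in the same columns have their time $0$ rows at least $2D_n$ apart, so they do not touch. By Lemma \ref{machine}(3), the two words for a grid edge begin at the same height on facing sides. All other facing colours are $0$. No brick lies to the left of the brick $(1,1)$.

(2) By (M2), the second brick has the same sign and displays a word beginning at the same height. If the two words had different lengths, a $0$ would face a $2$ and there would be a clash. So the labels agree. This determines the level, vertex and position of the second brick. No brick displays the label of the extra edge on its right.

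(3) The first claim holds because $\Gamma_n$ is connected and $(0,1)\notin U$. The second holds because the grid is $2$-edge-connected. Call a row or column of the grid \emph{mixed} if it meets both $U$ and its complement, and suppose there are $r$ mixed rows and $c$ mixed columns. Then $r+c\le|\partial U|$. If $|\partial U|<B_n$, there is an unmixed row and an unmixed column, so all unmixed lines lie in $U$ or all lie in its complement. One of these two sets then has at most $rc<B_n^2/4\le\lfloor B_n^2/2\rfloor$ elements.
\end{proof}

\section{Construction and Analysis of Canonical Paths}\label{sec:paths}

This section deals only with the lattice gas. Section \ref{sec:gen} gives a general bound for gases that can be taken apart locally. Section \ref{sec:loose} checks its hypothesis for our model, and Section \ref{sec:cong} bounds the congestion of the resulting single site paths.

\subsection{Canonical Path Bounds for Erodible Gases}\label{sec:gen}

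In this subsection the gas and $\beta>0$ are arbitrary.

\begin{defn}[Erodible Gas]
Consider a translation invariant family of nonempty finite configurations $Q$, called \emph{pieces}. Suppose that each has a weight $\theta(Q)$, invariant under translations, and an event ``$Q$ is \emph{loose}'' which depends only on the sites of $Q$ and their neighbours. The gas is \emph{erodible with range $R\in\N$} if these can be chosen so that all pieces have diameter at most $2R$ and:
\begin{enumerate}
\item[(P1)] If $Q$ is loose in $\sigma$, then $Q\subset\sigma$ and $\rho(Q,\sigma)\le\theta(Q)$.
\item[(P2)] In every configuration, every occupied site is at distance at most $R$ from a loose piece.
\item[(P3)] The sum $\theta_*$ of $\theta(Q)$ over translation classes of pieces is at most $10^{-5}R^{-4}$.
\end{enumerate}
\end{defn}

\begin{prop}[Consequences of Erodibility]\label{general}
An erodible gas has a unique Gibbs measure. If $z$ depends analytically on the inverse temperature, then the pressure is analytic at $\beta$. Furthermore, for every finite $\Lambda$ and every $f$,
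\begin{equation}\label{piecePI}
\var_{\mu_\Lambda}f\le8\sum_\eta\mu_\Lambda(\eta)\sum_{Q\text{ loose in }\eta}\big(f(\eta)-f(\eta\setminus Q)\big)^2 .
\end{equation}
\end{prop}

\begin{proof}
Put $\delta=81R^2\theta_*\le10^{-3}R^{-2}$ and $m=9R^2$. A piece has at most $m$ tiles. Call two pieces \emph{linked} if they are at distance at most $R+1$. The pieces within this distance of a given piece or site have total weight at most $(6R+3)^2\theta_*\le\delta$. There are at most $4^i$ rooted plane trees with $i$ edges. Therefore, for each piece $Q$,
\begin{equation}\label{trees}
\sum_{\{Q_1,\dots,Q_i\}}\ \prod_{l=1}^i\theta(Q_l)\le(4\delta)^i,
\end{equation}
where the sum is over sets of $i$ further pieces which together with $Q$ are connected by links.

\medskip\noindent\textbf{Step 1 (Peeling).} A \emph{cluster} is a connected component of the set of tiles. Given a cluster $\gamma$ and a site $x$ of it, regard $\gamma$ as a configuration by itself and remove a loose piece $Q_1$ within distance $R$ of $x$. While tiles remain, choose a remaining tile adjacent to a removed one, and remove a piece within distance $R$ of it which is loose in what remains. Make all choices by a fixed rule.

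For each $i$ the pieces $Q_1,\dots,Q_i$ are connected by links. If $\gamma$ is a cluster of $\sigma$, put $\sigma_i=\sigma\setminus(Q_1\cup\dots\cup Q_i)$. Looseness is local, so $Q_i$ is loose in $\sigma_{i-1}$. Thus
\begin{equation}\label{peel}
\rho(Q_1\cup\dots\cup Q_i,\sigma)\le\prod_{l=1}^i\theta(Q_l).
\end{equation}
In particular, a finite cluster made of $i$ pieces has $W(\gamma)\le\prod_l\theta(Q_l)$ and $|\gamma|\le im$. By \eqref{trees},
\begin{equation}\label{clustersum}
\sum_{\gamma\ni x}W(\gamma)e^{2|\gamma|/m}\le\sum_{i\ge1}\delta(4\delta)^{i-1}e^{2i}\le8\delta ,
\end{equation}
where $\gamma$ ranges over finite connected configurations. Write $\gamma\nsim\gamma'$ if two of these overlap or are adjacent. Since $40\delta\le1/m$,
\begin{equation}\label{KP}
\sum_{\gamma'\nsim\gamma}W(\gamma')e^{2|\gamma'|/m}\le\frac{|\gamma|}m,
\qquad\text{and hence}\qquad
\sum_{\gamma'\nsim\gamma}W(\gamma')|\gamma'|\le\frac{|\gamma|}2 .
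\end{equation}

\medskip\noindent\textbf{Step 2 (Equilibrium).} The measure $\mu_\Lambda$ is a polymer model with weights $W$ and incompatibility relation $\nsim$. We use the theorem of Koteck\'y and Preiss \cite{KP}. It states that if $\sum_{\gamma'\nsim\gamma}|W(\gamma')|e^{|\gamma'|/m}\le|\gamma|/m$ for all $\gamma$, then the finite volume partition functions do not vanish and the cluster expansions of their logarithms converge. Moreover, the terms involving a polymer incompatible with $\gamma$ have total absolute value at most $|\gamma|/m$.

Since $|H(\gamma)|\le C|\gamma|$, the spare factor in \eqref{KP} gives this hypothesis in a complex neighbourhood of $\beta$. The finite volume pressures are analytic and uniformly bounded there, so their limit is analytic by Vitali's theorem. The expansion also shows that $\mu_\Delta$ has a limit as $\Delta\uparrow\Z^2$ through arbitrary finite sets.

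Let $\mu$ be any Gibbs measure. If $x$ lies in an infinite cluster, then the peeling never stops. By \eqref{dlr}, \eqref{trees} and \eqref{peel}, this has probability at most $\delta(4\delta)^{i-1}$ for every $i$. So all clusters are almost surely finite. Delete from $[-N:N]^2$ the clusters which meet its complement, together with their neighbours, and call the rest $\Delta_N$. The event $\{\Delta_N=\Delta\}$ depends only on the sites outside $\Delta$, and on this event $\Delta$ is surrounded by vacancies. The conditional law inside $\Delta$ is therefore $\mu_\Delta$. As $\Delta_N\uparrow\Z^2$ almost surely, $\mu$ equals the limit above.

\medskip\noindent\textbf{Step 3 (Poincar\'e inequality).} Following \cite{FFG,CGGPSV}, consider the chain in which each cluster is deleted at rate $1$, and each $\gamma$ in $\Lambda$ compatible with all present clusters is added at rate $W(\gamma)$. It is reversible for $\mu_\Lambda$. Run two copies with the same clocks, and let $d$ be the total size of the clusters present in exactly one copy. Deletions decrease $d$ at rate $d$. A new discrepancy must be incompatible with an existing one, so by \eqref{KP} additions increase $d$ at rate at most $d/2$. Thus the mean of $d$ decays at least as fast as $e^{-t/2}$. Applying this to an eigenfunction shows that the spectral gap is at least $1/2$, that is,
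\[
\var_{\mu_\Lambda}f\le2\sum_\sigma\mu_\Lambda(\sigma)\sum_{\gamma\text{ cluster of }\sigma}\big(f(\sigma)-f(\sigma\setminus\gamma)\big)^2 .
\]
Peel each $\gamma$ from its lexicographically first site. By the Cauchy--Schwarz inequality,
\[
\big(f(\sigma)-f(\sigma\setminus\gamma)\big)^2\le2\sum_i i^2\big(f(\sigma_{i-1})-f(\sigma_i)\big)^2 .
\]
The triple $(\sigma,\gamma,i)$ can be recovered from $\eta=\sigma_{i-1}$, $Q=Q_i$ and the set $\{Q_1,\dots,Q_{i-1}\}$. By \eqref{trees} and \eqref{peel}, the total coefficient of $(f(\eta)-f(\eta\setminus Q))^2$ is at most $4\mu_\Lambda(\eta)\sum_{i\ge1}i^2(4\delta)^{i-1}\le8\mu_\Lambda(\eta)$.
\end{proof}

\subsection{Path Construction: Loose Pieces}\label{sec:loose}

We return to the gas of Section \ref{sec:model}. Set
\[
L=\lceil\beta^2e^{A\beta}\rceil,\qquad n_*=\lfloor A^{-1}\ln L\rfloor=\beta+O(\ln\beta).
\]
For every $M\ge1$ we have $z^L\le e^{-\beta^2/2}$, and also $e^{\beta J}\ge L^{14}$. Call a raft \emph{small} if its level is at most $n_*$. A small raft has $B_n^2\le L^{1/4}$ and diameter at most $CB_nw_n<L$, so it has at most $L^2$ tiles. A brick of level $n$ has at least $e^{An}$ tiles, so any brick with fewer than $L$ tiles belongs to a small raft. For a raft $G$, let $U_G(\sigma)$ be the set of bricks of $G$ which are contained in $\sigma$.

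\begin{defn}[Pieces]
There are two kinds of piece.
\begin{enumerate}
\item A \emph{scrap} is a rod or a stack with fewer than $2L$ tiles. It has weight $\theta=e^{-\beta K/2}$. A scrap $Q$ is loose if $Q\subset\sigma$ and $\rho(Q,\sigma)\le e^{-\beta K/2}$.
\item A \emph{fragment} is a nonempty set $U$ of bricks of a small raft which is connected in $\Gamma_n$. It has weight $\theta=e^{-\beta J|\partial U|}$. It is loose if $U\subset\sigma$ and every port in $\partial U$ faces a vacancy.
\end{enumerate}
\end{defn}

Up to translation and a bounded number of choices, a scrap is determined by its width, its height, and the places where the $k$ sequences $u_j$ change in its bottom row. So there are at most $CL^{k+2}$ translation classes of scraps, and by the choice of $K$,
\begin{equation}\label{scrapsum}
\text{the translation classes of scraps have total weight at most }e^{-2\beta J}.
\end{equation}

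A rod or stack has at most two boundary sides of strength $4K$, two of strength $K$, and four ports, the last by Lemma \ref{machine}(1). The same holds for any initial segment of it in \emph{reading order}, that is, row by row from the top and from left to right. Hence
\begin{equation}\label{eleven}
\text{any initial segment of a rod or stack has total boundary strength at most }11K .
\end{equation}

\begin{lemma}[Loose Scraps]\label{scraps}
The following scraps in $\sigma$ are loose:
\begin{enumerate}
\item a single tile which is in a clash;
\item a scrap with at least $L$ tiles;
\item an incomplete rod which is not contained in a longer rod;
\item a stack which is not a brick and has only vacancies directly above and below it.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (1), removal lowers the energy by at least $16K-3\cdot4K$. In case (2), we have $\rho\le e^{-\beta^2/2+11K\beta}$ by \eqref{removal} and \eqref{eleven}. In case (3), an end of strength $4K$ is unmatched, and the matched sides have total strength at most $2K+J$. In case (4), a side of strength $K$ is unmatched, and the matched sides have total strength at most $4J\le K/2$. The last two cases now follow from \eqref{removal}.
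\end{proof}

The next lemma says that, away from loose scraps, a configuration consists of correctly joined bricks.

\begin{lemma}[Local Structure]\label{structure}
Let $\sigma$ be any configuration.
\begin{enumerate}
\item Let $V$ be a possibly empty union of bricks of $\sigma$, no two tiles of which clash, and let $x\notin V$ be occupied. Suppose that no loose scrap disjoint from $V$ is within distance $L$ of $x$. Then $x$ lies in a brick with fewer than $L$ tiles, none of which is in a clash.
\item Let $G$ be a raft and $U=U_G(\sigma)$. If no loose scrap disjoint from $U$ is within distance $L+1$ of $G$, then every port in $\partial U$ faces a vacancy.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Every clash involves a tile outside $V$. So by Lemma \ref{scraps}(1), no tile at distance less than $L$ from $x$ is in a clash. Let $y\notin V$ be occupied and at distance at most $L$ from $x$. The maximal rod through $y$ is disjoint from $V$. It has fewer than $L$ tiles, since otherwise $L$ consecutive tiles including $y$ would form a loose scrap. It is then complete by Lemma \ref{scraps}(3).

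We now grow a stack, starting from the rod through $x$. While the stack has fewer than $L$ tiles, none of them is in a clash. If there is a tile $y$ directly above or below the stack, it matches the stack through (M3), so $y\notin V$. The rod through $y$ is then complete, and by Lemma \ref{stacks} it extends the stack. We add it and continue.

The first stack in this procedure with at least $L$ tiles would have fewer than $2L$, and would be loose. So the procedure stops at a stack with fewer than $L$ tiles and with only vacancies above and below it. This is a brick by Lemma \ref{scraps}(4).

(2) Suppose that a port in $\partial U$ faces an occupied site $x$. By Lemma \ref{rafts}(1), $x\notin U$. By part (1) with $V=U$, the site $x$ lies in a brick with no clash. By Lemma \ref{rafts}(2), this is the brick of $G$ at the other end of the edge. It therefore belongs to $U$, which is a contradiction.
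\end{proof}

\begin{prop}[Erodibility]\label{erodible}
There is a $\beta_0$, not depending on $M\ge1$, such that for $\beta\ge\beta_0$ the gas is erodible with the pieces above, $R=3L$ and $\theta_*\le L^{-13}$. If $M$ is large enough, the gas is erodible for every $\beta>0$.
\end{prop}

\begin{proof}
Condition (P1) holds for scraps by definition, and for fragments by \eqref{removal} and $z\le1$.

For (P2), let $x$ be occupied and suppose that no loose scrap is within distance $3L$ of $x$. By Lemma \ref{structure}(1) with $V=\emptyset$, the site $x$ lies in a brick of a small raft $G$. By Lemma \ref{structure}(2), the component of this brick in $U_G(\sigma)$ is a loose fragment.

For (P3), note that $\Gamma_n$ has at most $2B_n^2$ edges and that $\partial U$ determines $U$. With \eqref{scrapsum}, this gives
\[
\theta_*\le e^{-2\beta J}+2\sum_{n\le n_*}\sum_{j\ge1}(2B_n^2e^{-\beta J})^j\le Le^{-\beta J}\le L^{-13}\le10^{-5}R^{-4}.
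\]
None of these estimates depends on $M$.

For $\beta<\beta_0$, take instead $R=1$, and let the pieces be single tiles which are loose whenever present. They satisfy $\rho\le ze^{16K\beta_0}\le M^{-1}e^{(A+16K)\beta_0}$. Using the last quantity as the weight, (P3) holds when $M$ is large. We fix such an $M$.
\end{proof}

\subsection{Path Analysis: Bounds on Congestion}\label{sec:cong}

We now remove each piece one tile at a time, and apply the usual congestion bound \cite{Sinclair}.

\begin{prop}[Relaxation of the Gas]\label{gasPI}
For large $\beta$, every finite $\Lambda$ and every $f$,
\[
\var_{\mu_\Lambda}f\le e^{\beta E(n_*)+C\beta}\,\mathcal E_{\mu_\Lambda}(f).
\]
\end{prop}

\begin{proof}
We remove a scrap in reading order. For a fragment, we order the vertices of the grid row by row, and remove the bricks in this order, each in reading order. Every initial segment of the grid is connected, and is joined to the rest of the grid by at most $B_n+1$ edges.

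These paths have length at most $L^2$. Fix a transition from a configuration $\zeta$ which removes the tile at $y$. By \eqref{piecePI} and the Cauchy--Schwarz inequality, it suffices to show that
\begin{equation}\label{congestion}
\sum_{(\eta,Q)}\frac{\mu_\Lambda(\eta)}{\mu_\Lambda(\zeta)}\le e^{\beta E(n_*)+C\beta},
\end{equation}
where the sum is over pairs, with $Q$ loose in $\eta$, whose path uses this transition.

At most $e^{C\beta}$ scraps contain $y$. Each of them determines $\eta$, and contributes at most $e^{11K\beta}$ by \eqref{removal} and \eqref{eleven}.

At most $L^3$ small rafts contain $y$. Fix one of them, $G$, of level $n$. This determines the brick $v$ containing $y$, the part $P$ of that brick which precedes $y$, and the set $I$ of bricks of $G$ which precede $v$. Let $U$ be a fragment of $G$ occurring in the sum, and put $U'=U\cap I$. Then $\eta=\zeta\cup P\cup U'$. Since $U$ is loose, it is the component of $v$ in $U_G(\eta)$. So $U'$ determines the pair $(\eta,U)$.

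Let $X$ be the set of edges joining $U'$ to $I\setminus U'$. These lie in $\partial U$, so their ports face vacancies in $\eta$. The only matched boundary sides of $U'$ with positive strength are ports leading to $U\setminus I$, and there are at most $B_n+1$ of these. Applying \eqref{removal} to $U'$ and then to $P$ gives
\[
H(\eta)-H(\zeta)\ge J|X|-J(B_n+1)-11K .
\]
Since $I$ is connected, each $X$ arises from at most two sets $U'$. As $z\le1$, the contribution of $G$ to \eqref{congestion} is at most
\[
2(1+e^{-\beta J})^{2B_n^2}\,e^{\beta J(B_n+1)+11K\beta}\le e^{\beta E(n_*)+C\beta}.\qedhere
\]
\end{proof}

\section{Analysis of the Full Model: Proof of Theorem \ref{main}}\label{sec:proof}

\subsection{Absence of a Phase Transition}

Here $\beta>0$ is arbitrary. By Propositions \ref{general} and \ref{erodible}, the gas has a unique Gibbs measure $\mu$ and an analytic pressure. By \eqref{Z}, $\psi$ is analytic too. For large $\beta$ the pressure of the gas lies between $0$ and $8\delta\le CL^{-11}$, by \eqref{clustersum}, which gives the formula in Remark \ref{thermo}.

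Let $\pi$ be a Gibbs measure of the full model, and let $\Lambda$ be a box. Extend $\Lambda$ by $N$ columns on each side to obtain $\Delta$. Condition on $\sigma$ outside $\Lambda$ and on $\xi$ outside $\Delta$, and sum over $s$ and the vacancy states in $\Delta$. The resulting weight of $\sigma$ in $\Lambda$ is its gas weight multiplied by one factor for each row. This factor is proportional to the probability that a two state Markov chain, started from the left boundary spin, ends at the right boundary spin. The transition probabilities of this chain are bounded below, and its last $N$ steps do not involve $\Lambda$. So changing $\sigma$ in $\Lambda$ multiplies the factor by $1+o(1)$ as $N\to\infty$, uniformly in the conditioning.

It follows that the law of $\sigma$ is a Gibbs measure of the gas, and so equals $\mu$. Given $\sigma$, the vacancy states are independent. The rows of $s$ are noninteracting one dimensional systems with bounded nearest neighbour interactions, so their conditional law is unique. Hence $\pi$ is unique, and $\pi_\Lambda\to\pi$ as $\Lambda\uparrow\Z^2$. Reversing all $s_x$ and the signs of all tiles preserves $\mathcal H$, so $\pi(s_0)=0$. This proves part (1).

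\subsection{Upper Bound}

We transfer Proposition \ref{gasPI} to the full model by conditioning on $\sigma$. Attach independent variables $\omega_x\in[0:M]$ to all sites of a box $\Lambda$, each with the law of a vacancy state, and let $\tau_x=\omega_x$ at vacant sites. Let $\nu_\sigma$ be the conditional law of $(\omega,s)$ given $\sigma$, and put $\bar f(\sigma)=\nu_\sigma(f)$. Then
\begin{equation}\label{total}
\var_{\pi_\Lambda}f=\mu_\Lambda(\var_{\nu_\sigma}f)+\var_{\mu_\Lambda}\bar f .
\end{equation}

Under $\nu_\sigma$, the spins $s$ form independent Ising chains with coupling $K/2$ and no field, each with a fixed left end and a free right end. The total Dobrushin influence on any spin is at most $\tanh(\beta K)$. The heat bath dynamics for $\nu_\sigma$ therefore has spectral gap at least $1-\tanh(\beta K)\ge e^{-2K\beta}$, and
\begin{equation}\label{chain}
\var_{\nu_\sigma}f\le e^{2K\beta}\sum_x\nu_\sigma(|\nabla_xf|^2).
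\end{equation}

Fix $\sigma$. For each $x\in\Lambda$ choose $\sigma^x$, equal to $\sigma$ off $x$, so that $|\nabla_x\bar f|(\sigma)\le2|\bar f(\sigma^x)-\bar f(\sigma)|$. The density $g_x=d\nu_{\sigma^x}/d\nu_\sigma$ depends only on $(s_{x-e_1},s_x)$ and is at most $e^{K\beta}$. It has conditional mean $1$ given the other rows and the spins to the left of $x$. Thus the functions $g_x-1$ are orthogonal in $L^2(\nu_\sigma)$. We have
\[
\bar f(\sigma^x)-\bar f(\sigma)=\nu_\sigma\big(g_x\,[f(\sigma^x,\cdot)-f(\sigma,\cdot)]\big)+\operatorname{Cov}_{\nu_\sigma}\big(g_x,f(\sigma,\cdot)\big).
\]
The square of the first term is at most $e^{2K\beta}\nu_\sigma(|\nabla_xf|^2)$. By Bessel's inequality, the squares of the second terms sum to at most $e^{2K\beta}\var_{\nu_\sigma}f$. Together with \eqref{chain}, this gives $\mathcal E_{\mu_\Lambda}(\bar f)\le e^{C\beta}\mathcal E_{\pi_\Lambda}(f)$.

Combining this with \eqref{total}, \eqref{chain} and Proposition \ref{gasPI}, we obtain
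\[
\var_{\pi_\Lambda}f\le e^{\beta E(n_*)+C\beta}\,\mathcal E_{\pi_\Lambda}(f).
\]
For local $f$, let $\Lambda\uparrow\Z^2$ and use \eqref{compare}. Since $n_*\le(1+\eps)\beta$, this proves $\trel\le T_+$. The function $s_0$ has mean $0$ and variance $1$, so the spectral theorem gives
\begin{equation}\label{spectral}
0\le\corr(t)\le e^{-t/\trel}\le e^{-t/T_+}.
\end{equation}

\subsection{Lower Bound}

We first show that surrounding a partly built raft with other tiles cannot make it much more likely.

\begin{lemma}[Partly Built Rafts]\label{partial}
Let $G$ be a small raft of level $n$. Every nonempty set $U$ of its bricks satisfies $\mu(U_G=U)\le2e^{-\beta J|\partial U|}$. Consequently, for $j\ge1$,
\begin{equation}\label{tail}
\mu(|\partial U_G|\ge j)\le4\,(2B_n^2e^{-\beta J})^j .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{structure}(2), on $\{U_G=U\}$ either all ports in $\partial U$ face vacancies, or there is a loose scrap $Q$ disjoint from $U$ within distance $L+1$ of $G$. The first event has probability at most $e^{-\beta J|\partial U|}$, by \eqref{dlr} and \eqref{removal}. In the second case, removing $Q$ does not change $U_G$. So \eqref{dlr} and \eqref{scrapsum} give
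\[
\mu(U_G=U)\le e^{-\beta J|\partial U|}+CL^2e^{-2\beta J}\mu(U_G=U).
\]
The last coefficient is at most $1/2$, which proves the first claim. The second follows because $\partial U$ determines $U$.
\end{proof}

Define
\[
n_1=\lfloor(1-\eps)\beta\rfloor,\qquad n_2=\lfloor(1-\eps/2)\beta\rfloor,\qquad \ell=\lceil\beta e^{\beta J}/w_{n_2}\rceil,\qquad S=[-\ell:0]\times\{0\}.
\]
Then $L\le\ell\le e^{\beta J}$. For $n\le n_*$, the number of rafts of level $n$ which meet $S$ is between $\ell w_n$ and $C\ell B_nw_n$. In particular, at most $\ell L$ small rafts meet $S$. We show that $S$ typically contains a tile, and that all its tiles belong to long lived rafts.

\medskip\noindent\textbf{Step 1 ($S$ contains a tile).} Let $G$ be a raft of level $n_2$ which meets $S$. By \eqref{star}, it has at most $Ce^{(1+\eps/4)An_2}=o(e^{A\beta})$ tiles. Hence $z^{|G|}\to1$, and $W(G)\ge e^{-\beta J}/2$.

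Let $F_G$ be the event that $G$ is a cluster and is the only cluster meeting $S$. Its probability is $W(G)$ times the probability that $S$, the sites of $G$ and the neighbours of $G$ are all vacant. By (P1), (P2) and \eqref{dlr}, a given site is occupied with probability at most $\delta\le CL^{-11}$. Therefore
\[
\mu(F_G)\ge\tfrac12e^{-\beta J}\big(\mu(S\text{ is vacant})-5L^2\delta\big).
\]
There are at least $\beta e^{\beta J}$ such events, and they are disjoint. So $\mu(S\text{ is vacant})\le2/\beta+5L^2\delta\to0$.

\medskip\noindent\textbf{Step 2 (Good configurations).} Call $\sigma$ \emph{good} if none of the following events occurs.
\begin{enumerate}
\item There is a loose scrap within distance $L$ of $S$. By \eqref{dlr} and \eqref{scrapsum}, this has probability at most $C\ell Le^{-2\beta J}$.
\item Some small raft $G$ meeting $S$ has $U_G\notin\{\emptyset,G\}$. By Lemma \ref{rafts}(3) and \eqref{tail}, this has probability at most $4\ell L(Le^{-\beta J})^2$.
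\item Some raft of level less than $n_1$ meeting $S$ is contained in $\sigma$. By Lemma \ref{partial} and \eqref{star}, this has probability at most $C\ell B_{n_1}w_{n_1}e^{-\beta J}\le C\beta w_{n_1}^{1+\eps/4}/w_{n_2}$.
\end{enumerate}
All three bounds tend to zero, the last because $(1+\eps/4)(1-\eps)<1-\eps/2$. By Lemma \ref{structure}(1), in a good configuration every tile on $S$ belongs to a raft which is contained in $\sigma$ and has level in $[n_1:n_*]$.

\medskip\noindent\textbf{Step 3 (The bottleneck).} Consider the stationary dynamics. Suppose that $\sigma(0)$ and $\sigma(t)$ are both good and differ on $S$. Then some raft $G$ meeting $S$, of level $n\in[n_1:n_*]$, has $U_G=G$ at one of these times and $U_G=\emptyset$ at the other. An update changes $U_G$ by at most one brick. So some update at a site of $G$ during $[0,t]$ leaves exactly $\lfloor B_n^2/2\rfloor$ bricks in $U_G$, and then $|\partial U_G|\ge B_n$ by Lemma \ref{rafts}(3).

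By \eqref{star}, we have $2B_n^2\le e^{\eps\beta J}$. Heat bath updates preserve $\pi$, so by \eqref{tail} the expected number of such updates is at most
\[
tL^2\mu(|\partial U_G|\ge B_n)\le4tL^2e^{-(1-\eps)\beta JB_n}\le4tL^2e^{-(1-\eps)\beta E(n_1)}.
\]
Summing over at most $\ell L$ rafts and using Step 2, we find that $\sigma(0)=\sigma(t)$ on $S$ with probability $1-o(1)$, uniformly in
\[
t\le\exp\big((1-\eps)\beta E(n_1)-2J\beta\big).
\]

\medskip\noindent\textbf{Step 4 (The spin at the origin).} For every $x$ we have $\pi(s_x\ne\hat s_x)\le e^{-K\beta}$, since this holds under each $\pi_\Lambda$ with $x\in\Lambda$. As $\ell e^{-K\beta}\to0$, Step 1 shows that with probability $1-o(1)$ the spin $s_0$ equals the sign of the rightmost tile of $S$. Applying this at times $0$ and $t$, and using Step 3, we conclude that $\corr(t)\to1$ uniformly in $t\le T_-$. By \eqref{spectral}, this implies $\trel\ge T_-$, and the proof of Theorem \ref{main} is complete. \qed

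\section{Undecidability: Proof of Theorem \ref{undec}}\label{sec:undec}

Given a Turing machine, let $E(n)=n$ if it halts on the empty input within $n$ steps, and $E(n)=1$ otherwise. This function is admissible and satisfies $\ln E(n)=o(n)$. A counter machine for $E$, and a suitable $a$, can be computed from the Turing machine. The construction in Section \ref{sec:model} is explicit. The conditions on $\beta_0$ in Section \ref{sec:loose} are explicit inequalities in the constants of the construction, so $\beta_0$ and $M$ can be computed as well.

All interaction values of the resulting model lie in $\Z+\Z\ln2$, and Theorem \ref{main} applies for every $\eps$. If the machine never halts then $\trel\le e^{C\beta}$, and if it halts then $\ln\trel\sim\beta^2$. An algorithm separating these two cases would solve the halting problem. \qed

\end{document}
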